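\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Demailly's affineness criterion]{Demailly's affineness criterion\\
without the topological hypothesis}
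\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a connected complex manifold with a strictly plurisubharmonic
exhaustion $\varphi$ of finite Monge--Amp\`ere volume, such that
$\Ric(dd^ce^\varphi)\ge-dd^c\psi$ with $\psi\le A\varphi+B$. Demailly
proved in 1985 that $X$ is affine algebraic if its even Betti numbers are
finite, and left open whether this topological hypothesis is needed. We
show that it is needed in every dimension $n\ge2$, and that it becomes
superfluous as soon as $|\psi|\le A\varphi+B$. This gives a purely analytic
characterization of affine algebraic manifolds. We also determine exactly
when the algebra of $\varphi$-polynomial functions is finitely generated.
The proofs combine charts defined by good denominators and Shilov's
idempotent theorem with $L^2$ methods and the finite generation of
canonical rings. We apply the result to complete K\"ahler manifolds of
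nonnegative Ricci curvature.
\end{abstract}
\maketitle

\section{Introduction}

By Grauert's solution of the Levi problem \cite{Gr}, a complex manifold is
Stein if and only if it carries a smooth strictly plurisubharmonic
exhaustion function. Affine algebraic manifolds are Stein, and one would
like to recognize them by the behaviour of such a function at infinity.
Demailly \cite{Dem85} found a criterion of this kind, consisting of two
analytic conditions and a topological one. In this paper we determine the
role of the topological condition, and we characterize affine manifolds
without it.

Let $X$ be a connected complex manifold of dimension $n\ge1$, and let
$\varphi:X\to[0,\infty)$ be a smooth strictly plurisubharmonic exhaustion.
With $dd^c=\frac i{2\pi}\partial\bar\partial$, put
\[
 \alpha=dd^c\varphi,\qquad \beta=dd^ce^\varphi,\qquad
 \Ric\beta=-dd^c\log\det\beta .
\]
Demailly's conditions are the following.
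\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $V:=\int_X\alpha^n<\infty$.
\item $\Ric\beta\ge-dd^c\psi$ for a continuous function $\psi$ with
$\psi\le A\varphi+B$, where $A,B\ge0$ are constants.
\item The spaces $H^{2q}(X,\R)$ are finite dimensional.
\end{enumerate}
We measure the growth of a Borel function $u:X\to[-\infty,\infty)$ by
\[
 \delta(u)=\limsup_{r\to\infty}\frac1{r^2}\int_{\{\varphi<r\}}u^+\,
 d\varphi\wedge d^c\varphi\wedge\alpha^{n-1},
\]
and we write
\[
 \cA=\bigl\{f\in\cO(X):\ \delta(\log|f|^2)<\infty\bigr\}
\]
for Demailly's algebra of \emph{$\varphi$-polynomial} functions.

Demailly \cite[Section~9]{Dem85} proved that $X$ is biholomorphic to an
affine algebraic manifold if and only if (D1)--(D3) hold for some
$\varphi$; the last step of his proof is due to Mok \cite{Mok}. The
criterion was applied to Grauert tubes by Aguilar and Burns \cite{AB}, and
Song \cite{Song} recently revised it in order to show that an entire
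Grauert tube is affine off a subset of codimension one. Conditions (D1)
and (D2) produce algebraic charts on $X$, and (D3) ensures that finitely
many of them suffice. Whether (D3) can be dispensed with was left open in
\cite{Dem85}. The question arises only for $n\ge2$, since every open
Riemann surface satisfies (D3).

In one step we adapt an argument of Van and Chi \cite{VC}, who studied the Oka--Weil
theorem for monomial subalgebras of $\C[z_1,\ldots,z_n]$. They single out
the monomials whose inversion recovers all the coordinates. A character
that is not a point evaluation must annihilate these monomials, and for a
finitely generated algebra Shilov's idempotent theorem excludes such
characters from the hull. Accordingly, we call a nonzero $h\in\cA$ a
\emph{good denominator} if $\cA[1/h]$ is finitely generated and the
evaluation map
\[
 X_h=\{h\ne0\}\longrightarrow\Spec\cA[1/h]
\]
is biholomorphic. Here $\Spec$ of a finitely generated algebra is regarded
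as a complex space. Under (D1) and (D2) the good charts $X_h$ cover $X$
(Proposition~\ref{prop:cover}), and the argument of \cite{VC} shows that
$X=\Spec\cA$ whenever $\cA$ is finitely generated
(Theorem~\ref{thm:chart}). The problem is thus to reach a finite stage.
Our first result says that a lower bound for $\psi$ achieves this.

\begin{mainthm}\label{thmA}
A connected complex manifold $X$ is biholomorphic to an affine algebraic
manifold if and only if it has a smooth strictly plurisubharmonic
exhaustion $\varphi\ge0$ such that
\[
 \int_X(dd^c\varphi)^n<\infty,\qquad
 \Ric(dd^ce^\varphi)\ge-dd^c\psi,\qquad |\psi|\le A\varphi+B
\]
for some continuous function $\psi$ and some constants $A,B\ge0$. For
every such $\varphi$ the algebra $\cA$ is finitely generated and
$X\to\Spec\cA$ is biholomorphic.
\end{mainthm}

In particular, (D1) and $\Ric\beta\ge-A\,dd^c\varphi$ already imply that
$X$ is affine. Theorem~\ref{thmA} is deduced from an exact criterion,
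modelled on the finite-stage criterion \cite[Theorem~4.1]{VC}. By a
\emph{character} we mean a unital $\C$-algebra homomorphism to $\C$; no
continuity is required.

\begin{mainthm}\label{thmB}
Assume \textup{(D1)} and \textup{(D2)}. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cA$ is finitely generated.
\item All characters of $\cA$ are evaluations at points of $X$.
\item $h_1q_1+\cdots+h_kq_k=1$ for some good denominators $h_i$ and some
$q_i\in\cA$.
\item There is a continuous function $\psi'$ with
\[
 \delta(\psi')<\infty,\qquad \Ric\beta\ge-dd^c\psi',\qquad
 \int_Xe^{-\psi'}\beta^n<\infty .
\]
\end{enumerate}
When they hold, $X\to\Spec\cA$ is biholomorphic.
\end{mainthm}

These conditions can fail. The next theorem answers the question on (D3)
in its original form.

\begin{mainthm}\label{thmC}
For every $n\ge2$ there is a simply connected $n$-dimensional Stein
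manifold $X$ with trivial canonical bundle which satisfies \textup{(D1)}
and \textup{(D2)}, with $\psi$ smooth and $\Ric\beta=-dd^c\psi$, and for
which $H^2(X,\R)$ is infinite dimensional. In particular, $X$ is not
homeomorphic to any algebraic variety.
\end{mainthm}

Liu \cite{Liu16} proved Yau's conjecture that the holomorphic functions of
polynomial growth on a complete K\"ahler manifold of nonnegative
bisectional curvature form a finitely generated algebra. Under a bound on
the Ricci curvature alone, compactification theorems usually require
control of the volume growth and of the full curvature tensor; see for
instance \cite{Liu21}. Theorem~\ref{thmB} gives a result in which a
potential takes the place of these assumptions.

\begin{mainthm}\label{thmD}
Let $(X,\omega)$ be a connected complete K\"ahler manifold with
$\Ric\omega\ge0$, and let $\varrho=1+\operatorname{dist}(o,\cdot)$ for
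some $o\in X$. Suppose that a smooth function $\varphi$ satisfies
\[
 \varphi\ge c\log\varrho,\qquad |d\varphi|\le C/\varrho,\qquad
 0<dd^c\varphi\le C\varrho^N\omega
\]
with positive constants $c,C,N$. Then the algebra of holomorphic functions
of polynomial growth on $X$ is finitely generated, and $X$ is
biholomorphic to its spectrum.
\end{mainthm}

Section~\ref{sec:good} constructs the good denominators, and
Section~\ref{sec:chart} treats finitely generated algebras.
Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:finite},
Theorem~\ref{thmC} in Section~\ref{sec:example}, and Theorem~\ref{thmD} in
Section~\ref{sec:application}. Neither Demailly's criterion nor Mok's
theorem is used in the proofs. Remark~\ref{rem:open} records a question
that lies between Theorems~\ref{thmB} and~\ref{thmC}.

\section{Functions of finite degree and good denominators}\label{sec:good}

In Sections~\ref{sec:good}--\ref{sec:finite} we assume (D1), and we fix a
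continuous function $\psi$ with
\begin{equation}\label{eq:standing}
 \Ric\beta\ge-dd^c\psi,\qquad \delta(\psi)<\infty .
\end{equation}
By Lemma~\ref{lem:degree}(a), condition (D2) implies \eqref{eq:standing}.
Note that $\cA$ does not depend on $\psi$.

For a holomorphic $n$-form $\tau$ put
$dV_\tau=i^{n^2}\tau\wedge\bar\tau$. The relation
$dV_\tau=\|\tau\|^2\beta^n$ defines a pointwise norm on the canonical
bundle $K_X$, and hence on its powers. The inequality in
\eqref{eq:standing} means that the metric $\|\cdot\|^2e^{-\psi}$ on
$K_X^{-1}$ has semipositive curvature. For $m\in\mathbb Z$ and
$s\in H^0(X,K_X^{-m})$ we put
\[
 \deg s=\delta(\log\|s\|^2),\qquad
 \cA_m=\{s\in H^0(X,K_X^{-m}):\ \deg s<\infty\},
\]
so that $\cA_0=\cA$. We need two results from $L^2$ theory.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item (H\"ormander's estimate \cite{Dem82}.) Let $L$ be a line bundle on
the Stein manifold $X$, with a continuous metric whose curvature current
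is at least $\alpha$. For every smooth, compactly supported,
$\bar\partial$-closed $L$-valued $(n,1)$-form $\eta$ there is $u$ with
$\bar\partial u=\eta$ and
$\int|u|_\alpha^2\alpha^n\le C_n\int|\eta|_\alpha^2\alpha^n$.
\item (Ohsawa--Takegoshi extension from a point \cite{Oh}.) Let $X'$ be a
Stein manifold, $f:X'\to\C^n$ a local biholomorphism,
$\tau=df_1\wedge\cdots\wedge df_n$, and $v$ a continuous plurisubharmonic
function on $X'$. For every $x\in X'$ there is $a\in\cO(X')$ with $a(x)=1$
and
\[
 \int_{X'}\frac{|a|^2e^{-v}\,dV_\tau}{(1+|f-f(x)|^2)^{n+1}}
 \le C_ne^{-v(x)} .
\]
\end{enumerate}

The next two lemmas are essentially contained in \cite{Dem85}, and the
counting argument in the second goes back to Siegel. We prove them in the
form needed here.

\begin{lemma}\label{lem:degree}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\delta$ vanishes on constants, $\delta(\varphi)\le V$, and both
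$\delta(u+v)$ and $\delta(\max(u,v))$ are at most $\delta(u)+\delta(v)$.
In particular, each $\cA_m$ is a vector space and
$\cA_m\cA_{m'}\subset\cA_{m+m'}$.
\item If $v$ is real valued and $\int_Xe^{u-v}\beta^n<\infty$, then
$\delta(u)\le\delta(v)$.
\item For $x_0\in X$ there is $C_0$ such that $\ord_{x_0}f\le C_0\deg f$
for all nonzero $f\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu=d\varphi\wedge d^c\varphi\wedge\alpha^{n-1}$. The function
$\frac12(r-\varphi)_+^2$ is of class $C^{1,1}$ and has compact support.
Integrating by parts, we get for every smooth $u$
\begin{equation}\label{eq:jensen}
 \frac12\int_X(r-\varphi)_+^2\,dd^cu\wedge\alpha^{n-1}
 =\int_{\{\varphi<r\}}u\,\nu-\int_X(r-\varphi)_+\,u\,\alpha^n .
\end{equation}
For $u=1$ this gives $\nu(\{\varphi<r\})\le Vr$, and (a) follows. Since
\begin{equation}\label{eq:beta}
 \beta^n=e^{n\varphi}(\alpha^n+n\nu)\ge\nu
\end{equation}
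and $u^+\le v^++e^{u-v}$, we obtain (b).

If $u\ge0$ is smooth and plurisubharmonic, we divide \eqref{eq:jensen} by
$r^2$ and let $r\to\infty$, which gives
$\int_Xdd^cu\wedge\alpha^{n-1}\le2\delta(u)$. Take $u=\log(1+k|f|^2)$ and
let $k\to\infty$. The Poincar\'e--Lelong formula yields
\[
 \int_X[\dv f]\wedge\alpha^{n-1}\le2\deg f .
\]
By Lelong's inequality in a coordinate ball around $x_0$, the left side is
at least a fixed positive multiple of $\ord_{x_0}f$.
\end{proof}

For $m\ge-1$ and a continuous plurisubharmonic function $v$ with
$\delta(v)<\infty$, let
\[
 H(m,v)=\Bigl\{s\in H^0(X,K_X^{-m}):\
 \int_X\|s\|^2e^{-(m+1)\psi-v}\beta^n<\infty\Bigr\}.
\]
The integral is the squared $L^2$ norm of $s$, regarded as an $n$-form
with values in the semipositive bundle
$(K_X^{-m-1},\|\cdot\|^2e^{-(m+1)\psi-v})$. By Lemma~\ref{lem:degree}(b),
\begin{equation}\label{eq:bounded}
 \deg s\le(m+1)\delta(\psi)+\delta(v)\qquad\text{for }s\in H(m,v).
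\end{equation}

\begin{lemma}\label{lem:siegel}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $m\ge-1$ the space $\cA_m$ is dense in $H^0(X,K_X^{-m})$.
\item The spaces $H(m,v)$ are finite dimensional.
\item The fraction field $\cK$ of $\cA$ is finitely generated over $\C$,
of transcendence degree $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $s\in H^0(X,K_X^{-m})$ and $r>0$. Choose a smooth compactly
supported function $\theta$ equal to $1$ on $\{\varphi\le r+2\}$, and put
$v_k=\varphi+k(\varphi-r-1)_+$. By (L1) there are $u_k$ with
$\bar\partial u_k=s\,\bar\partial\theta$ and
\[
 \int_X\|u_k\|^2e^{-(m+1)\psi-v_k}\beta^n\le Ce^{-k}.
\]
On $\{\varphi<r+1\}$ the sections $u_k$ are holomorphic and tend to $0$ in
$L^2$. Hence $\theta s-u_k\in H(m,v_k)\subset\cA_m$ converges to $s$
uniformly on $\{\varphi\le r\}$.

(b) By (a), $\cA_1$ and $\cA_{-1}$ are nonzero, and so is $\cA_{-m}$.
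Multiplication by a nonzero element of $\cA_{-m}$ maps $H(m,v)$
injectively onto a subspace of $\cA$ on which the degree is bounded, by
\eqref{eq:bounded}. By Lemma~\ref{lem:degree}(c), the elements of this
subspace are determined by a jet of fixed order at $x_0$.

(c) Since $X$ is Stein, (a) provides $f_1,\ldots,f_n\in\cA$ that form
local coordinates at $x_0$. They are algebraically independent. Put
$\kappa=\sum_i\deg f_i$, fix an integer $e>(C_0\kappa)^n$, and let
$g\in\cA$. The polynomials $P$ in $n+1$ variables, of degree at most $d$
in each of the first $n$ and at most $e$ in the last, form a space of
dimension $(d+1)^n(e+1)$, and they satisfy
$\deg P(f,g)\le d\kappa+e\deg g$. For large $d$ we have
\[
 (d+1)^n(e+1)>\bigl(C_0(d\kappa+e\deg g)+1\bigr)^n .
\]
Hence for some $P\ne0$ the function $P(f,g)$ vanishes at $x_0$ to order
greater than $C_0(d\kappa+e\deg g)$, and $P(f,g)=0$ by
Lemma~\ref{lem:degree}(c). Thus every element of $\cA$ has degree at most
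$e$ over $\C(f)$. An extension generated by finitely many elements of
$\cA$ has a primitive element in their $\C$-linear span, so
$[\cK:\C(f)]\le e$.
\end{proof}

Let now $f\in\cA^n$ be such that
$\tau=df_1\wedge\cdots\wedge df_n\not\equiv0$, and put
\begin{equation}\label{eq:notation}
 X'=\{\tau\ne0\},\qquad w=\psi+\log\|\tau\|^2,\qquad
 \ell=(n+1)\log(1+|f|^2).
\end{equation}
The manifold $X'$ is Stein, $w$ is continuous and plurisubharmonic on
$X'$, and $e^{-\psi}\beta^n=e^{-w}dV_\tau$ there. The following use of
(L2) is the one made in Demailly's regularization theorem \cite{Dem92}.

\begin{lemma}\label{lem:bergman}
Let $m\ge-1$, let $s_1,\ldots,s_k$ be an orthonormal basis of
$H(m,\varphi+\ell)$, and write $s_i=a_i\tau^{-m}$. Then there is a
constant $C$ with
\begin{equation}\label{eq:bergman}
 (m+1)w+\varphi\le\log\sum_i|a_i|^2+\ell+C\qquad\text{on }X'.
\end{equation}
\end{lemma}

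\begin{proof}
Let $x\in X'$, apply (L2) with $v=(m+1)w+\varphi$, and put
$s=a\tau^{-m}$. Since $1+|f-f(x)|^2\le2(1+|f|^2)(1+|f(x)|^2)$, we have
\[
 \int_{X'}\|s\|^2e^{-(m+1)\psi-\varphi-\ell}\beta^n
 =\int_{X'}|a|^2e^{-v-\ell}\,dV_\tau\le C'e^{\ell(x)-v(x)} .
\]
Being locally square integrable, $s$ extends holomorphically across
$\{\tau=0\}$, so $s\in H(m,\varphi+\ell)$. Expanding $s$ in the basis and
using the Cauchy--Schwarz inequality, we get
$1=|a(x)|^2\le C'e^{\ell(x)-v(x)}\sum_i|a_i(x)|^2$.
\end{proof}

Algebraic charts on $X$ were first obtained in \cite{Dem85}. The
inequality \eqref{eq:bergman} leads to them quickly.

\begin{proposition}\label{prop:cover}
For every $x\in X$ there is a good denominator $h$ with $h(x)\ne0$.
Moreover, $df_1\wedge\cdots\wedge df_n\in\cA_{-1}$ for all $f\in\cA^n$.
\end{proposition}

\begin{proof}
Let $f\in\cA^n$ with $\tau\not\equiv0$, and let $x\in X'$. By
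Lemma~\ref{lem:siegel}(a), every point of $X$ arises in this way.

If $g\in\cK$ satisfies a monic equation with coefficients $c_i\in\cA$,
then $|g|\le1+\sum|c_i|$, so $g\in\cA$. Hence there is a normal finitely
generated subalgebra $\cB\subset\cA$ which contains the $f_i$ and has
fraction field $\cK$. Let $Y=\Spec\cB$, let $\pi:X\to Y$ be the evaluation
map, and let $Y'\subset Y$ be the Zariski open set where $Y$ is smooth and
$f$ is \'etale. On $X'$ the map $\pi$ is an immersion. As $Y$ is locally
irreducible of dimension $n$, it is there a local biholomorphism onto an
open set $\Omega\subset Y'$.

Let $x_1\in X'$ and $y=\pi(x_1)$. Every $g\in\cA$ is a rational function
on $Y$ which is holomorphic near $y$, hence regular at $y$. Thus $bg=b'$
with $b,b'\in\cB$ and $b(y)\ne0$, so $g$ is constant on $\pi^{-1}(y)$.
Since $\cA$ separates points, $\pi^{-1}(y)=\{x_1\}$. Therefore
$\pi^{-1}(\Omega)=X'$, and $\pi:X'\to\Omega$ is biholomorphic. In
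particular, the fibres of $f$ on $X'$ have bounded cardinality, whence
$\int_Xe^{-\ell}dV_\tau<\infty$ and $\tau\in H(-1,\ell)\subset\cA_{-1}$.

We claim that $\Omega$ is Zariski open. Fix a nonzero $\sigma\in\cA_1$ and
apply Lemma~\ref{lem:bergman} with $m=-1$. The functions
$a_i=(\sigma s_i)/(\sigma\tau)$ belong to $\cK$. Choose a nonzero
$b\in\cB$ such that $Y_b=\{b\ne0\}\subset Y'$ and such that
$1/(\sigma\tau)$ and all $a_i$ belong to $\cB[1/b]$. Then
$\pi^{-1}(Y_b)\subset X'$. If $\pi(x_k)\to y\in Y_b$, then $\varphi(x_k)$
is bounded by \eqref{eq:bergman}, so a subsequence of $(x_k)$ converges in
$X$, and $y\in\Omega$. Thus $\Omega\cap Y_b$ is nonempty, open and closed
in the connected set $Y_b$, and $Y_b\subset\Omega$.

Let $Z$ be the union of those irreducible components of $Y'\cap\{b=0\}$
which miss $\Omega$. A function holomorphic on $\Omega$ is holomorphic off
$\{b=0\}$ and near some point of each of the remaining components. By
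Hartogs' theorem it extends to $Y'\setminus Z$. Since $\Omega\cong X'$ is
Stein, it follows that $\Omega=Y'\setminus Z$, which proves the claim.

Finally, choose $h\in\cB$ with $\pi(x)\in Y_h\subset\Omega$. Then
$\pi:X_h\to Y_h$ is biholomorphic. All elements of $\cA$ are regular on
$Y_h$, so $\cA[1/h]=\cB[1/h]$ and $h$ is good.
\end{proof}

Each good chart $X_h$ is a smooth affine variety with function field
$\cK$. A rational function which is holomorphic on it is regular, so
\begin{equation}\label{eq:localize}
 \cK\cap\cO(X)\subset\cA[1/h].
\end{equation}
The product of a good denominator and a nonzero element of $\cA$ is again
good.

\section{Good charts and finitely generated algebras}\label{sec:chart}

The following consequence of the Oka--Weil theorem is
\cite[Lemma~3.2]{VC}; it also follows from Shilov's idempotent theorem
\cite{Gam}. We write $\widehat L$ for the polynomial hull of $L$.

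\begin{lemma}\label{lem:shilov}
If $L$ and $E$ are disjoint compact subsets of $\C^N$ with
$\widehat L=L\cup E$, then $E$ is empty.
\end{lemma}

The next proof adapts that of \cite[Theorem~3.3]{VC}.

\begin{theorem}[Chart theorem]\label{thm:chart}
If $\cA$ is finitely generated, then $X\to\Spec\cA$ is biholomorphic.
\end{theorem}

\begin{proof}
Let $\pi=(g_1,\ldots,g_N)$ be a system of generators, and identify
$Y=\Spec\cA$ with the Zariski closure of $\pi(X)$ in $\C^N$. Let
$E\subset Y$ be the common zero set of the good denominators. By
Proposition~\ref{prop:cover}, $\pi$ maps $X$ biholomorphically onto
$Y\setminus E$.

Let $K\subset X$ be compact. By Lemma~\ref{lem:siegel}(a), its hull $K'$
with respect to $\cA$ is its holomorphically convex hull, so $K'$ is
compact. Put $L=\pi(K')$. Then $\widehat L\subset Y$. A point of
$\widehat L\setminus E$ has the form $\pi(x)$, where $|g(x)|\le\sup_K|g|$
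for all $g\in\cA$, so it lies in $L$. Hence
\[
 \widehat L=L\cup(\widehat L\cap E),
\]
and Lemma~\ref{lem:shilov} gives $\widehat L\cap E=\varnothing$. Thus $E$
misses the polynomial hull of every compact subset of $Y\setminus E$.

Suppose that $y\in E$. Take an irreducible curve in $Y$ through $y$ which
is not contained in $E$. Its normalization provides an analytic disc with
centre $y$ and boundary in $Y\setminus E$. By the maximum principle, $y$
lies in the polynomial hull of this boundary, a contradiction.
\end{proof}

\section{Volume forms of finite mass: reaching a finite stage}
\label{sec:finite}

The main step in Theorem~\ref{thmB} is (iv)$\Rightarrow$(i). We convert a
volume form of finite mass and nonnegative Ricci curvature into a divisor
with mild singularities on a projective model of $\cK$. This divisor
bounds the number of hypersurfaces by which $X$ exceeds one good chart,
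and it makes $\cA$ a quotient of a canonical ring. Birational geometry was
used for a related purpose by Sun and Zhang \cite{SZ}, in their proof that
K\"ahler--Ricci shrinkers are quasi-projective.

A \emph{smooth klt pair} $(W,\Gamma)$ will mean a smooth projective
variety $W$ with a $\Q$-divisor $\Gamma$ which has simple normal crossing
support and coefficients in $[0,1)$. We write $a(F;W,\Gamma)$ for the
discrepancy of a prime divisor $F$ over $W$, and we identify such divisors
with their valuations. We use three known results.
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item (Strong openness \cite{GZ}.) If $G$ is holomorphic, $v$ is
plurisubharmonic, and $|G|^2e^{-v}$ is integrable near a point of $\C^n$,
then so is $|G|^2e^{-(1+\varepsilon)v}$ for some $\varepsilon>0$.
\item (\cite[Proposition~2.36]{KM}.) A smooth klt pair has only finitely
many exceptional divisors of discrepancy at most $0$.
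\item (\cite[Corollary~1.1.2]{BCHM}.) For a smooth klt pair, the ring
$\bigoplus_{k\ge0}H^0(W,\lfloor k(K_W+\Gamma)\rfloor)$ is finitely
generated.
\end{enumerate}

Up to the end of the proof of Proposition~\ref{prop:fg} we assume that
\[
 \mu=e^{-\psi}\beta^n\quad\text{has finite mass}.
\]
We fix $f,\tau,w,\ell$ as in \eqref{eq:notation}, and a good denominator
$h$ with $U:=X_h\subset X'$. Such an $h$ is obtained by multiplying any
good denominator by $\sigma\tau$, where $0\ne\sigma\in\cA_1$. Let $W_0$ be
a smooth projective compactification of $U$ such that $W_0\setminus U$ is
a divisor.

\begin{lemma}\label{lem:open}
The function $e^{\varepsilon(\ell-w)}$ is $\mu$-integrable for all small
$\varepsilon>0$. For each $g\in\cA[1/h]$ the same holds for
$|g|^\varepsilon$. Consequently $\cA=\cK\cap\cO(X)$.
\end{lemma}

\begin{proof}
Since $W_0$ is compact, it suffices to prove integrability near a point of
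$W_0\setminus U$. Let $t$ be a local equation of the boundary and $z$ a
system of local coordinates. For $m=0$ the functions $a_i$ in
\eqref{eq:bergman} belong to $\cA$, so they are regular on $U$; so are $f$
and $\tau$. Hence, for a large integer $N$, the functions
\[
 w+(N-1)\log|t|^2\qquad\text{and}\qquad \ell+N\log|t|^2
\]
are bounded above, and $t^N\tau=G\,dz_1\wedge\cdots\wedge dz_n$ with $G$
holomorphic. Thus $w_0=w+N\log|t|^2$ extends to a plurisubharmonic
function across $\{t=0\}$, and the density of $\mu=e^{-w}dV_\tau$ is a
constant multiple of $|G|^2e^{-w_0}$. By (M1), $e^{-\varepsilon w_0}$ is
locally $\mu$-integrable for small $\varepsilon>0$. By the choice of $N$,
\[
 \ell-w\le C-w_0,\qquad -\log|t|^2\le C-w_0 .
\]
Since $|g|\le C|t|^{-k}$ for some $k$, the first two assertions follow.

If $g\in\cK\cap\cO(X)$, then $g\in\cA[1/h]$ by \eqref{eq:localize}, so
$\int_X|g|^{\varepsilon}e^{-\psi}\beta^n<\infty$ for some $\varepsilon>0$.
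Lemma~\ref{lem:degree}(b) now gives $g\in\cA$.
\end{proof}

If $m\ge0$ and $s\in\cA_m$, then $s\tau^m\in\cA$ by
Proposition~\ref{prop:cover}. Hence $s=(s\tau^m)\tau^{-m}$ defines a
rational section of $K_W^{-m}$ on every smooth variety $W$ with function
field $\cK$. We denote its divisor by $\dv_W(s)$.

\begin{lemma}\label{lem:klt}
There are $m\ge2$, a nonzero $s\in\cA_m$, and a birational morphism
$W\to W_0$ from a smooth projective variety, such that
$\Delta=\frac1m\dv_W(s)$ has simple normal crossing support and all its
coefficients are smaller than $1$.
\end{lemma}

\begin{proof}
Choose $m\ge2$ so large that $e^{(\ell-w)/m}$ is $\mu$-integrable, and let
$s_i=a_i\tau^{-m}$ be as in Lemma~\ref{lem:bergman}. Since $\varphi\ge0$,
inequality \eqref{eq:bergman} gives
\begin{equation}\label{eq:integrable}
 \int_U\Bigl(\sum_i|a_i|^2\Bigr)^{-1/m}dV_\tau
 \le C\int_Ue^{(\ell-w)/m}\,d\mu<\infty .
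\end{equation}
By Hironaka's theorem we can choose $W\to W_0$ so that
$\dv_W(s_i)=P+M_i$, where $P$ has simple normal crossing support and the
$M_i$ are effective divisors without a common point. In local coordinates
on $W$, the density of the volume form on the left of
\eqref{eq:integrable} is comparable to $|p|^{-2/m}$, where $p$ is a
meromorphic local equation of $P$. Hence the coefficients of $P/m$ are
smaller than $1$. Let $s$ be a general linear combination of the $s_i$. By
Bertini's theorem, $\dv_W(s)=P+M$, where $M$ is reduced, has no component
in common with $P$, and $P+M$ has simple normal crossing support. As
$1/m<1$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:fg}
If $\mu$ has finite mass, then $\cA$ is finitely generated.
\end{proposition}

\begin{proof}
Take $m,s,W,\Delta$ as in Lemma~\ref{lem:klt}, and write
$\Delta=\Delta^+-\Delta^-$ with $\Delta^\pm$ effective and without common
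components. Then $(W,\Delta^+)$ is a smooth klt pair. On every smooth
model $W'$ of $\cK$ we have
$m\dv_{W'}(\tau)+\dv_{W'}(s)=\dv_{W'}(s\tau^m)$. Therefore
$K_W+\Delta\sim_\Q0$, and every prime divisor $F$ on such a model
satisfies
\begin{equation}\label{eq:discrepancy}
 a(F;W,\Delta)=-\tfrac1m\ord_F(s).
\end{equation}

Let $F$ be an irreducible component of the analytic hypersurface
$\{h=0\}\subset X$. By Proposition~\ref{prop:cover} it meets a good chart
$X_{h'}$. The intersection is an irreducible component of the zero set of
the regular function $h$ on $X_{h'}$, so it is an algebraic prime divisor.
Hence $\ord_F$ is a divisorial valuation of $\cK$. Since $s$ is
holomorphic on $X$, \eqref{eq:discrepancy} gives
\[
 a(F;W,\Delta^+)\le a(F;W,\Delta)\le0 .
\]
Let $\cV$ be the set of all these valuations. By (M2), only finitely many
of them are exceptional over $W$, and the others are components of the
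divisor of $h$ on $W$. Thus $\cV$ is finite. A meromorphic function on $X$
without polar divisor is holomorphic, so Lemma~\ref{lem:open} gives
\begin{equation}\label{eq:valuative}
 \cA=\{g\in\cA[1/h]:\ v(g)\ge0\ \text{for all }v\in\cV\}.
\end{equation}

Replace $W$ by a higher smooth projective model on which every element of
$\cV$ is a divisor, and on which the support of $\dv_W(s)$, the
exceptional divisors over $W_0$ and the preimage of $W_0\setminus U$
together have simple normal crossings. The coefficients of
$\Delta=\frac1m\dv_W(s)$ are still smaller than $1$, by
\eqref{eq:discrepancy} and because all discrepancies of a klt pair exceed
$-1$. Let $D$ be the sum of the prime divisors of $W$ which neither belong
to $\cV$ nor are strict transforms of prime divisors of $U$. This sum is
finite. By \eqref{eq:valuative}, $\cA$ is the algebra of regular functions
on $W\setminus D$. Since $s$ is holomorphic on $X$, the divisor $\Delta^-$
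is supported in $D$.

For small rational $\varepsilon>0$, the pair $(W,\Delta^++\varepsilon D)$
is a smooth klt pair, and
\[
 K_W+\Delta^++\varepsilon D\sim_\Q D':=\Delta^-+\varepsilon D .
\]
By (M3), the ring $\bigoplus_kH^0(W,kqD')$ is finitely generated for a
sufficiently divisible integer $q>0$. The divisor $D'$ is effective with
support exactly $D$, so this ring maps onto $\bigcup_kH^0(W,kqD')=\cA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The implication (i)$\Rightarrow$(ii) and the last assertion follow from
Theorem~\ref{thm:chart}.

(ii)$\Rightarrow$(iii). If (iii) fails, the good denominators lie in a
maximal ideal. The algebra $\cA$ has countable dimension over $\C$, since
it is contained in a finitely generated algebra $\cA[1/h]$. Hence the
residue field is $\C$. By Proposition~\ref{prop:cover}, the resulting
character is not a point evaluation.

(iii)$\Rightarrow$(i). Let $\cB\subset\cA$ be a finitely generated
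subalgebra which contains all $h_i$ and $q_i$ and satisfies
$\cB[1/h_i]=\cA[1/h_i]$ for all $i$. For $g\in\cA$ there is $N$ with
$h_i^Ng\in\cB$ for all $i$. The $h_i^N$ generate the unit ideal of $\cB$,
so $g\in\cB$.

(i)$\Rightarrow$(iv). By Theorem~\ref{thm:chart}, generators
$z_1,\ldots,z_N$ of $\cA$ embed $X$ as a closed algebraic submanifold of
$\C^N$. The elements of $\cA_1$ are rational and holomorphic, hence
regular, and by Lemma~\ref{lem:siegel}(a) they have no common zero. So
finitely many of them, say $\sigma_1,\ldots,\sigma_l$, have none. Put
\[
 \psi'=\log\sum_i\|\sigma_i\|^2+k\log(1+|z|^2),\qquad k\ge0 .
\]
Then $\delta(\psi')<\infty$ and $\Ric\beta\ge-dd^c\psi'$. The volume form
$\beta^n/\sum\|\sigma_i\|^2$ depends only on the $\sigma_i$. Its density
with respect to the finite measure $(dd^c\log(1+|z|^2))^n$ is a continuous
semialgebraic function on the closed set $X$, so it has polynomial growth.
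Hence $e^{-\psi'}\beta^n$ has finite mass for large $k$.

(iv)$\Rightarrow$(i). Take $\psi=\psi'$ in \eqref{eq:standing} and apply
Proposition~\ref{prop:fg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\varphi$ and $\psi$ be as in the theorem, and put
$\psi'=\psi+(A+n+1)\varphi$. By \eqref{eq:beta} and the bound
$\nu(\{\varphi<r\})\le Vr$,
\[
 \int_Xe^{-\psi'}\beta^n\le e^B\int_Xe^{-\varphi}(\alpha^n+n\nu)<\infty .
\]
Thus condition (iv) of Theorem~\ref{thmB} holds.

Conversely, let $X\subset\C^N$ be a closed algebraic submanifold. As in
\cite{Dem85} we take $\varphi=\log(1+|z|^2)$, so that $\int_X\alpha^n$ is
the degree of $X$. Choose finitely many regular sections $\sigma_i$ of
$K_X^{-1}$ without common zeros, and put $\psi=\log\sum\|\sigma_i\|^2$.
Then $\Ric\beta\ge-dd^c\psi$. Since $\beta=dd^c|z|^2$, both $e^\psi$ and
$e^{-\psi}$ are continuous semialgebraic functions on $X$, and therefore
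$|\psi|\le A\varphi+B$.
\end{proof}

\section{A case in which no finite stage suffices}\label{sec:example}

We now prove Theorem~\ref{thmC}. The surface is obtained by an infinite
sequence of affine modifications in the sense of \cite{KZ}. In the
language of \cite{FJ}, their centres follow an infinitely singular
valuation of finite thinness, but nothing from that theory is needed. The
point is that a double pole of a $2$-form can reproduce itself under
blowing up, while leaving behind a curve along which the form is regular
and nonzero.

Let $\Theta=x^{-2}\,dx\wedge dy$. A \emph{stage} is a triple $(S,D,Z)$,
where $S$ is a smooth projective surface with a birational morphism to
$\mathbb P^2$, and $D+Z$ is a reduced simple normal crossing divisor with
$Z$ irreducible, such that
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $\dv_S\Theta=-2Z-P$, where $P$ is effective with support $D$;
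\item $D$ is the support of an effective ample divisor $H$.
\end{enumerate}
The initial stage $(S_0,D_0,Z_0)$ consists of $\mathbb P^2$, the line at
infinity and the line $\{x=0\}$.

\begin{lemma}\label{lem:stage}
Let $(S,D,Z)$ be a stage and let $z\in Z\setminus D$. There are a stage
$(S',D',Z')$, a morphism $\sigma:S'\to S$ which is an isomorphism over
$S\setminus\{z\}$, and a smooth irreducible curve $E\subset S'$, disjoint
from $Z'$ and not contained in $D'$, such that
\[
 \sigma(Z'\cup E)=\{z\},\qquad \sigma^{-1}(D)\subset D',\qquad
 \sigma^{-1}(D\cup Z)=D'\cup Z'\cup E .
\]
\end{lemma}

\begin{proof}
We perform five blow-ups, keeping the names of strict transforms. The
order of $\Theta$ along a new exceptional curve is one more than the sum
of its orders along the curves through the centre.
\[
\begin{array}{l|c|c}
 \text{centre}&\text{new curve}&\text{order of }\Theta\\ \hline
 z&G_1&-1\\
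 Z\cap G_1&G_2&-2\\
 Z\cap G_2&G_3&-3\\
 \text{a general point of }G_3&Z'&-2\\
 \text{a general point of }G_1&E&0
\end{array}
\]
Put $D'=D+Z+G_1+G_2+G_3$. Then everything except (S2) is clear. The curves
$Z,G_3,G_2,G_1$ form a chain, with $G_3^2=G_2^2=-2$ and $G_1^2=-3$. The
divisor
\[
 Q=13Z+8G_3+4G_2+G_1
\]
has intersection numbers $1,1,1,8,1$ with $G_1,G_2,G_3,Z',E$, so it is
$\sigma$-ample. Hence $k\sigma^*H+Q$ is ample for large $k$, and its
support is $D'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $n=2$ first. We apply Lemma~\ref{lem:stage} repeatedly, at points
$z_j\in Z_j\setminus D_j$ to be chosen below. This gives stages
$(S_j,D_j,Z_j)$ with ample divisors $H_j$, and curves $E_j\subset S_j$ for
$j\ge1$. Put
\[
 Y_j=S_j\setminus D_j,\qquad X_j=Y_j\setminus Z_j .
\]
Then $X_0=\C^*\times\C$, and $X_j$ is identified with the open subset
$X_{j+1}\setminus E_{j+1}$ of $X_{j+1}$. The increasing union
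$X=\bigcup_jX_j$ is a connected complex surface. By (S1), $\Theta$ is
holomorphic and nowhere zero on $X$. The blow-down $Y_{j+1}\to Y_j$ is the
identity on $X_j$ and maps $Y_{j+1}\setminus X_j$ to $z_j$. Hence there
are holomorphic maps
\[
 p_j:X\to Y_j,\qquad p_j=\mathrm{id}\ \text{on }X_j,\qquad
 p_j(X\setminus X_j)=\{z_j\}.
\]
We regard functions on $Y_j$ as functions on $X$, and on $Y_k$ for $k>j$.

Give $\cO(H_j)$ a smooth metric of positive curvature for which the
canonical section $t_j$ has norm at most $1$. Then
$\varphi_j=-\log|t_j|^2\ge0$ is a smooth strictly plurisubharmonic
exhaustion of $Y_j$. For numbers $\varepsilon_0=1$ and $\varepsilon_j>0$
put
\[
 \Phi_j=\sum_{i\le j}\varepsilon_i\varphi_i,\qquad
 V_j=\int_{X_0}(dd^c\Phi_j)^2,\qquad
 M_j=\sup_{X_0}\frac{\gamma(\Phi_j)^2}{dV_\Theta},
\]
where $\gamma(u)=dd^cu+du\wedge d^cu$. We claim that $V_j$ and $M_j$ are
finite and that, with all other choices fixed,
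\begin{equation}\label{eq:continuity}
 V_j\to V_{j-1},\qquad M_j\to M_{j-1}\qquad\text{as }\varepsilon_j\to0 .
\end{equation}
For $i\le j$ the form $dd^c\varphi_i$ extends smoothly to $S_j$, which
settles the case of $V_j$. Since the pull-back of $H_i$ is supported in
$D_j$, the form $\partial\varphi_i$ extends to a smooth section of the
logarithmic cotangent bundle of $(S_j,D_j)$. Hence $\gamma(\Phi_j)$ is a
smooth Hermitian form on the logarithmic tangent bundle. By (S1),
$\Theta^{-1}$ is a holomorphic section of the determinant
$\cO(-K_{S_j}-D_j)$ of this bundle. Therefore
$\gamma(\Phi_j)^2/dV_\Theta$ is a polynomial in $\varepsilon_j$ whose
coefficients are continuous on the compact surface $S_j$. This proves the
claim.

We now make the choices, in the order
$z_0,\varepsilon_1,z_1,\varepsilon_2,\ldots$. As soon as $X_i$ has been
constructed, we fix a Riemannian metric on it and an exhaustion
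$(K_{i,k})_{k\ge i}$ by compact sets. By \eqref{eq:continuity}, we can
take $\varepsilon_j$ so small that
\begin{equation}\label{eq:small}
 V_j<V_0+1,\qquad M_j<M_0+1,\qquad
 \|\varepsilon_j\varphi_j\|_{C^j(K_{i,j})}\le2^{-j}\quad(i\le j).
\end{equation}
The curve $Z_j$ meets the ample divisor $H_j$, so $\Phi_j$ is unbounded on
$Z_j\setminus D_j$. We can therefore choose $z_j$, after $\varepsilon_j$,
with
\begin{equation}\label{eq:far}
 \Phi_j(z_j)>j .
\end{equation}

By \eqref{eq:small}, the series $\varphi=\sum_j\varepsilon_j\varphi_j$
converges in $C^\infty_{\mathrm{loc}}(X)$. It is strictly plurisubharmonic
because $\varphi_j$ is so on $X_j$. By \eqref{eq:far}, the compact set
$\{\Phi_{j+1}\le j\}\subset Y_{j+1}$ lies in $X_j$, and $\varphi>j$ on
$X\setminus X_j$. Hence $\{\varphi\le j\}$ is a closed subset of that
compact set, so $\varphi$ is an exhaustion and $X$ is Stein.

The set $X\setminus X_0$ has measure zero, so Fatou's lemma gives
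$\int_X\alpha^2\le V_0+1$, which is (D1). Put
$\psi=\log(\beta^2/dV_\Theta)$. This function is smooth, and
$\Ric\beta=-dd^c\psi$. Since $\beta=e^\varphi\gamma(\varphi)$ and $X_0$ is
dense, \eqref{eq:small} gives
\[
 \psi\le2\varphi+\log(M_0+1),
\]
which is (D2).

The set $E=X\setminus X_0$ is a closed smooth curve in $X$, with
infinitely many components $E_j\cap X_j$. In the Gysin sequence
\[
 H^1(X_0,\R)\longrightarrow H^0(E,\R)\longrightarrow H^2(X,\R)
\]
the first space has dimension one, so the last is infinite dimensional.
The map $\pi_1(X_0)\to\pi_1(X)$ is surjective. Since $x$ vanishes to order
one along $E_1$, a small loop around $E_1$ generates $\pi_1(X_0)$. Hence
$X$ is simply connected.

For $n>2$ take $X\times\C^{n-2}$ with the exhaustion $\varphi+\lambda$,
where $\lambda=\log(1+|\zeta|^2)$, and with the form
$\Theta\wedge d\zeta_1\wedge\cdots\wedge d\zeta_{n-2}$. Condition (D1)
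follows from Fubini's theorem. Moreover,
\[
 \gamma(\varphi+\lambda)\le2\gamma(\varphi)+2\gamma(\lambda)
 \le2\gamma(\varphi)+2\,dd^c|\zeta|^2,
\]
so (D2) follows as before.
\end{proof}

\begin{remark}\label{rem:open}
The missing point is visible in the construction. The evaluations at the
points $z_j$ are compatible, so they define a character on the union of
the coordinate rings of the $Y_j$, which is a subalgebra of $\cA$. It is
not the evaluation at any point of $X$.

By Theorem~\ref{thmB}, conditions (D1) and (D2) imply that $X$ is affine
if $\int_Xe^{-\psi-k\varphi}\beta^n<\infty$ for some $k\ge0$. We have not
determined whether $e^{-\psi}$ can be replaced here by $e^{-t\psi}$ with
$0<t<1$. Theorem~\ref{thmC} shows that $t=0$ is not allowed.
\end{remark}

\section{Application: K\"ahler manifolds of nonnegative Ricci curvature}
\label{sec:application}

Condition (iv) of Theorem~\ref{thmB} concerns only the volume form
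$e^{-\psi'}\beta^n$. It can therefore be checked with the help of a metric
other than $\beta$.

\begin{proof}[Proof of Theorem~\ref{thmD}]
The function $\varphi$ is a nonnegative strictly plurisubharmonic
exhaustion. Put $I_k(R)=\int_{B(o,R)}\alpha^k\wedge\omega^{n-k}$. Let
$0\le\theta\le1$ be a Lipschitz function equal to $1$ on $B(o,R)$ and to
$0$ outside $B(o,2R)$, with $|d\theta|\le1/R$. The $(1,1)$-part of
$d\theta\wedge d^c\varphi$ lies between $\pm C'R^{-2}\omega$, so for
$1\le k\le n$ Stokes' theorem gives
\[
 I_k(R)\le-\int_Xd\theta\wedge d^c\varphi\wedge\alpha^{k-1}\wedge
 \omega^{n-k}\le C'R^{-2}I_{k-1}(2R).
\]
By the Bishop--Gromov inequality, $I_0(R)\le C''R^{2n}$. Hence $I_n$ is
bounded, which is (D1).

Put $\psi=\log(\beta^n/\omega^n)$. Then
$\Ric\beta=\Ric\omega-dd^c\psi\ge-dd^c\psi$. The hypotheses give
$\beta\le C'''e^\varphi\varrho^N\omega$ and $\varrho\le e^{\varphi/c}$, so
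(D2) holds. For large $k$ the function $\psi'=\psi+k\varphi$ satisfies
\[
 \int_Xe^{-\psi'}\beta^n=\int_Xe^{-k\varphi}\omega^n
 \le\int_X\varrho^{-ck}\omega^n<\infty .
\]
By Theorem~\ref{thmB}, $\cA$ is finitely generated and $X\cong\Spec\cA$.

It remains to identify $\cA$. A holomorphic function $g$ of polynomial
growth satisfies $\log|g|\le A'\varphi+B'$, so it belongs to $\cA$.
Conversely, let $g\in\cA$. Lemma~\ref{lem:open}, applied with $\psi'$,
gives $\int_X|g|^\varepsilon e^{-k\varphi}\omega^n<\infty$ for some
$\varepsilon>0$. The gradient bound gives
$\varphi\le\varphi(o)+C\log\varrho$, so
$\int_{B(o,R)}|g|^\varepsilon\omega^n$ grows at most polynomially in $R$.
Since $|g|^\varepsilon$ is subharmonic and $\Ric\omega\ge0$, the mean
value inequality of Li and Schoen \cite{LS} bounds $|g(x)|^\varepsilon$ by
a dimensional constant times the mean of $|g|^\varepsilon$ over
$B(x,\varrho(x))$. This ball contains $B(o,1)$ and lies in
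$B(o,2\varrho(x))$. Hence $g$ has polynomial growth.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
R.~Aguilar and D.~M.~Burns,
\emph{On the algebraicization of certain Stein manifolds},
arXiv:math/0010287.

\bibitem{BCHM}
C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{Dem82}
J.-P.~Demailly,
\emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e
vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e
k\"ahl\'erienne compl\`ete},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 457--511.

\bibitem{Dem85}
J.-P.~Demailly,
\emph{Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des
vari\'et\'es alg\'ebriques affines},
M\'em. Soc. Math. France (N.S.) \textbf{19} (1985).

\bibitem{Dem92}
J.-P.~Demailly,
\emph{Regularization of closed positive currents and intersection theory},
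J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem{FJ}
C.~Favre and M.~Jonsson, \emph{The Valuative Tree},
Lecture Notes in Mathematics \textbf{1853}, Springer, Berlin, 2004.

\bibitem{Gam}
T.~W.~Gamelin, \emph{Uniform Algebras}, Prentice-Hall, Englewood Cliffs,
NJ, 1969.

\bibitem{Gr}
H.~Grauert,
\emph{On Levi's problem and the imbedding of real-analytic manifolds},
Ann. of Math. (2) \textbf{68} (1958), 460--472.

\bibitem{GZ}
Q.~Guan and X.~Zhou,
\emph{A proof of Demailly's strong openness conjecture},
Ann. of Math. (2) \textbf{182} (2015), 605--616.

\bibitem{KZ}
S.~Kaliman and M.~Zaidenberg,
\emph{Affine modifications and affine hypersurfaces with a very transitive
automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem{KM}
J.~Koll\'ar and S.~Mori,
\emph{Birational Geometry of Algebraic Varieties},
Cambridge Tracts in Mathematics \textbf{134}, Cambridge University Press,
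1998.

\bibitem{LS}
P.~Li and R.~Schoen,
\emph{$L^p$ and mean value properties of subharmonic functions on
Riemannian manifolds}, Acta Math. \textbf{153} (1984), 279--301.

\bibitem{Liu16}
G.~Liu,
\emph{Gromov--Hausdorff limits of K\"ahler manifolds and the finite
generation conjecture}, Ann. of Math. (2) \textbf{184} (2016), 775--815.

\bibitem{Liu21}
G.~Liu,
\emph{Compactification of certain K\"ahler manifolds with nonnegative
Ricci curvature}, Adv. Math. \textbf{382} (2021).

\bibitem{Mok}
N.~Mok,
\emph{An embedding theorem of complete K\"ahler manifolds of positive
bisectional curvature onto affine algebraic varieties},
Bull. Soc. Math. France \textbf{112} (1984), 197--258.

\bibitem{Oh}
T.~Ohsawa,
\emph{On the extension of $L^2$ holomorphic functions II},
Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 265--275.

\bibitem{Song}
K.~Song,
\emph{Revised Demailly's affineness criterion and algebraization of entire
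Grauert tubes}, arXiv:2605.05582 (2026).

\bibitem{SZ}
S.~Sun and J.~Zhang,
\emph{K\"ahler--Ricci shrinkers and Fano fibrations}, preprint (2024).

\bibitem{VC}
Duong Thi Thuy Van and Kieu Phuong Chi,
\emph{Oka--Weil approximation theorem for polynomials with exponents in
compact convex sets in $\R^n$}, arXiv:2610.21181 (2026).

\end{thebibliography}
\end{document}
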